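\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Kum}{Kum}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\oo{\mathcal O}

\begin{document}
\title{Projective models of generic Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lagrangian fibrations over $\PP^n$, $n\geq4$, of possibly singular symplectic varieties, assuming that the discriminant has generic singularities. We prove that the dual variety of the discriminant is a surface with $2K=0$, a smooth cubic fourfold, or a non-normal hypersurface subject to explicit inequalities. For hyper-K\"ahler manifolds with a line bundle inducing the primitive polarization of the fibres, we exclude the last case and show that the manifold is of $K3^{[n]}$, generalized Kummer or OG10 type.
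\end{abstract}
\maketitle

\section{Introduction}
A symplectic variety is a normal projective variety whose smooth locus carries a holomorphic symplectic form that extends to a resolution. The known irreducible ones, smooth or not, are related to a short list of classical varieties. For instance, the orbifolds of Nikulin type, whose Riemann--Roch formula and first complete family of projective models are found in \cite{CGKK}, deform to relative Prym varieties of K3 surfaces \cite{MT}. One would like to know why K3 surfaces, abelian surfaces and cubic fourfolds keep appearing, and whether anything else can.

Lagrangian fibrations are a natural setting for this question, since by \cite{EM} every hyper-K\"ahler manifold with $b_2\geq5$ deforms to one with such a fibration, and the base is a projective space \cite{Hw,OA}. In this paper we recover the classical variety from the fibration, as the projective dual of the discriminant $\Delta\subset\PP^n$. We do so for fibrations which are \emph{generic} (Definition \ref{def:generic}). Roughly, this means that $\Delta$ is irreducible, that its conormal variety is smooth, and that only nodes and cusps occur in codimension two. We assume nothing on $b_2$, on the type of the polarization, or on the fibres being Jacobians.

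In Section \ref{sec:conormal} we compute the first two Chern classes of the conormal variety. Along the way we find an analogue of the $24$ singular fibres of an elliptic K3 surface (Proposition \ref{prop:cusps}).

\begin{thm}\label{thm:cusps}
A general plane section of the discriminant of a generic Lagrangian fibration over $\PP^n$, $n\geq2$, has $24(n+1)$ cusps. The sum of its degree and its class is $12(n+1)$.
\end{thm}

In Section \ref{sec:dual} we combine the Riemann--Roch formula on the conormal variety with Saito's vanishing theorem. This gives an inequality between the polar degrees $\delta_0=\deg\Delta,\delta_1,\delta_2,\dots$ of $\Delta$, which leads to our main result (see also Table \eqref{table}).

\begin{thm}\label{thm:main}
Let $X$ be a symplectic variety of dimension $2n\geq8$ with a generic Lagrangian fibration over $\PP^n$, and let $Y\subset(\PP^n)^\vee$ be the dual variety of the discriminant. Then one of the following holds.
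\begin{itemize}
\item[(a)] $Y$ is the image of a K3, Enriques, abelian or bielliptic surface $S$ with $2K_S=0$, under an immersion given by a complete linear system $|C|$. The first rational cohomology of the smooth fibres is $H^1(C,\Q_w)/H^1(S,\Q_w)$, where $w$ is the character of order at most two defined by $K_S$.
\item[(b)] $n=5$, $Y$ is a smooth cubic fourfold, and the smooth fibres are isogenous to the intermediate Jacobians of its hyperplane sections.
\item[(c)] $Y$ is a non-normal hypersurface and $\delta_0\leq6(n+1)\leq\delta_1\leq\delta_2$.
\end{itemize}
\end{thm}

In Section \ref{sec:smooth} we suppose that $X$ is smooth. We exclude case (c) and determine the deformation type.

\begin{thm}\label{thm:smooth}
Let $X$ be a projective hyper-K\"ahler manifold of dimension $2n\geq8$ with a generic Lagrangian fibration. Suppose that some line bundle on $X$ restricts to a primitive polarization of the general fibre. Then $X$ is of $K3^{[n]}$-type, of $\Kum_n$-type or of OG10-type.
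\end{thm}

These theorems fall short of an unconditional classification. We do not know that every Lagrangian fibration deforms to a generic one, we have not excluded (c) for singular $X$, and the argument needs $n\geq 4$.

The approach to classification through Lagrangian fibrations is due to Sawon, who computed $\deg\Delta$ in \cite{Sa1} and reconstructed K3 surfaces from fibrations by Jacobians in \cite{Sa2}. The closest recent work is by Fu, Wang and Zheng \cite{FWZ}. Without a genericity assumption, they prove that a hyper-K\"ahler manifold of dimension at least $20$ has $b_2\leq23$, with equality only for $K3^{[n]}$-type. They also use the Radon transform and find a surface in $(\PP^n)^\vee$. Their argument, based on root systems, requires $n\geq10$, so it does not reach the cubic fourfold. Lemma \ref{lem:RR} extends to our setting the computation of Debarre, Huybrechts, Macr\`i and Voisin \cite[Theorem 3.1]{DHMV} for principal polarizations. It uses Kim's idea \cite{Kim} that the kernel of the polarization should act on $X$.

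\section{The conormal variety of the discriminant}\label{sec:conormal}
Throughout, $(X,\sigma)$ is a symplectic variety of dimension $2n\geq4$ and $f\colon X\to P=\PP^n$ is a Lagrangian fibration. Such a map is equidimensional \cite[Proposition 114]{dCKS}.

\subsection{Generic fibrations}
Let $I\subset P\times P^\vee$ be the incidence variety, which is the projectivized cotangent bundle of both factors. The conormal variety of a hypersurface of $P$ is the closure in $I$ of the set of pairs (smooth point, tangent hyperplane).

\begin{defi}\label{def:generic}
The fibration $f$ is \emph{generic} if there is an irreducible hypersurface $\Delta\subset P$ with the following properties.
\begin{itemize}
\item[(G1)] Over an open set $P^\circ\subset P$ whose complement has codimension at least two, $X$ is smooth and $f$ is smooth outside $\Delta$. The fibre over $b\in\Delta\cap P^\circ$ is obtained by gluing two disjoint sections of a $\PP^1$-bundle over an abelian variety $Z_b$.
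\item[(G2)] The conormal variety $\Lambda$ of $\Delta$ is smooth, and it is finite over $\Delta$.
\item[(G3)] A general plane section of $\Delta$ has only nodes and ordinary cusps, and the local monodromy of $f$ at the cusps is not commutative.
\end{itemize}
\end{defi}

\begin{rem}
Consider the hyperplane sections of a general cubic fourfold, or of a K3 or abelian surface of Picard number one, embedded by a generator of large degree. They all have isolated singularities, which gives (G2). In a general net the singular ones have one node, two nodes or one cusp, which gives (G1) and (G3). So the three types in Theorem \ref{thm:smooth} occur; the line bundles are described in the proof of that theorem.
\end{rem}

From now on $f$ is generic. We use the following notation.
\begin{itemize}
\item $p\colon\Lambda\to P$ and $p^\vee\colon\Lambda\to P^\vee$ are the projections and $Y=p^\vee(\Lambda)$. By biduality $\Lambda$ is also the conormal variety of $Y$.
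\item $h$ and $y$ are the hyperplane classes of $P$ and $P^\vee$, and $x=h+y$. On $\Lambda$ the class $h$ is ample, and $\oo(-x)\subset p^*\Omega_P$ is the conormal line bundle.
\item $\delta_i=h^{n-1-i}y^i$, computed on $\Lambda$. Thus $\delta_0$ and $\delta_1$ are the degree and the class of a general plane section of $\Delta$. The Khovanskii--Teissier inequalities give $\delta_{i-1}\delta_{i+1}\leq\delta_i^2$.
\item $\Lambda_k\subset\Lambda$ is the preimage of a general $\PP^{k+1}\subset P$. For $k\geq1$ it is smooth and connected, of dimension $k$.
\item $V$ is the polarized variation of Hodge structure on $P\setminus\Delta$ given by the first cohomology of the smooth fibres.
\item $(\mathcal M,F)$ is the filtered left $\mathcal D_P$-module underlying the intersection complex of $V$ \cite{Sai1}. We index it so that $F_{-1}\mathcal M=0$ and $F_0\mathcal M$ extends $V^{1,0}$, and we put $G=\bigoplus G_k=\gr^F\mathcal M$.
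\end{itemize}
On homology, the monodromy around $\Delta$ is a transvection $\gamma\mapsto\gamma\pm Q(\gamma,a)a$, where $Q$ is the polarization. This formula determines the real vanishing cycle $a$ up to sign.

\begin{lem}\label{lem:T}
Contraction with $\sigma$ gives an isomorphism $T_P\simeq G_0$. The local system $V_\C$ is simple.
\end{lem}
\begin{proof}
For smooth $X$ the first claim is due to Matsushita \cite{Mat}. In general $X$ has rational singularities and $\omega_X\simeq\oo_X$, so $\omega_P\otimes G_0\simeq R^{n-1}f_*\oo_X$ by \cite{Sai3}. By \cite{Ko}, $Rf_*\oo_X$ is the sum of its shifted cohomology sheaves, and these are torsion free. Grothendieck duality then shows that each $\mathcal Ext^j(R^if_*\oo_X,\omega_P)$ is a summand of a torsion free sheaf. It therefore vanishes for $j>0$, and $G_0$ is locally free. Over $P^\circ$, contraction with $\sigma$ identifies $T_P$ with the bundle of relative logarithmic $1$-forms, which is $G_0$. This isomorphism extends to $P$.

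The semisimple local system $V_\C$ has exactly one simple summand with non-trivial monodromy around $\Delta$. The other summands are constant and would give a trivial summand of $T_P$.
\end{proof}

\subsection{Cusps and Chern classes}
\begin{prop}\label{prop:cusps}
A general plane section of $\Delta$ has $24(n+1)$ cusps, and
\begin{equation}\label{eq:K}
K_\Lambda=3y-(n-2)h,\qquad \delta_0+\delta_1=12(n+1).
\end{equation}
\end{prop}
\begin{proof}
Let $\Pi\subset P$ be a general plane. Away from the cusps, $T_P|_\Pi$ is the canonical extension of $V^{1,0}$. At a cusp choose coordinates in which $\Delta\cap\Pi$ is $4u^3+27v^2=0$. The local monodromy is generated by two non-commuting transvections satisfying the braid relation, so their vanishing cycles satisfy $Q(a_1,a_2)=\pm1$. Hence $V_\C$ is locally the sum of a trivial local system and of the local system of the Weierstrass family with coefficients $(u,v)$.

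Let $\pi\colon\widetilde\Pi\to\Pi$ be the stack-theoretic blow-up of the cusps with weights $(4,6)$. An exceptional curve is $E\simeq\PP(4,6)=\overline{\mathcal M}_{1,1}$, with $\oo_E(-E)=\oo(1)$ and $E^2=-1/24$. The monodromy around $E$ is trivial. So $V$ extends to the complement of the strict transform $\widetilde\Delta$, which is smooth and transverse to $E$. Let $\mathcal H$ be the canonical extension of $V^{1,0}$ to $\widetilde\Pi$.

A simple local system on $\mathcal M_{1,1}$ carries at most one polarized variation up to shift. Thus $V|_{E\setminus\widetilde\Delta}$ is the sum of the tautological variation and a constant one, and $\mathcal H|_E\simeq\oo(1)\oplus\oo^{n-1}$. Since $H^1(E,\oo(k))=0$ for $k\geq0$, this extends to an isomorphism $\mathcal H\simeq\oo(-E)\oplus\oo^{n-1}$ near $E$. In other words, $T_P|_\Pi$ has a local basis $\omega_1,\dots,\omega_n$ such that $s\omega_1,\omega_2,\dots,\omega_n$ is a basis of $\mathcal H$, where $s$ is a local equation of $E$.

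The canonical extension of $V$ has nilpotent residues, hence trivial rational Chern classes, and it is an extension of $\mathcal H^\vee$ by $\mathcal H$. This gives Mumford's relation $\ch_2(\mathcal H)=0$. If $\kappa$ is the number of cusps, we obtain
\[
0=\ch_2(\pi^*T_P)+\kappa\,\frac{E^2}2=\frac{n+1}2-\frac{\kappa}{48}.
\]

We now compute the class of the cuspidal locus. For a flat family of $1$-cycles $\gamma$ in the fibres, the $1$-form $\alpha_\gamma(\xi)=\int_\gamma\iota_\xi\sigma$ is closed. Near a general point of $\Delta=\{t=0\}$ the form $\alpha_a$ is holomorphic. If $Q(\gamma,a)\neq0$, so is $\alpha_\gamma-c\log(t)\,\alpha_a$ for some $c\neq0$. Differentiating, we see that $t^{-1}dt\wedge\alpha_a$ is holomorphic, so $\alpha_a$ is conormal to $\Delta$. Therefore $\alpha_a^2$ is a single-valued section of $\oo(-2x)$ over a dense open subset of $\Lambda$.

As $p$ is finite, the order of this section along any divisor can be read on $\Lambda_1$. Integration over $a$ is a nowhere zero functional on $\mathcal H|_{\widetilde\Delta}$, because the weight two part of each limit mixed Hodge structure has type $(1,1)$. So $\alpha_a^2$ has no zero or pole away from the cusps. At $E\cap\widetilde\Delta$ the functional is non-zero on $s\omega_1$, and $s^2$ is a local parameter of $\Lambda_1$. So $\alpha_a^2$ has a simple pole at each cusp.

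The cuspidal divisor $R\subset\Lambda$ thus belongs to $|2x|$, and $\kappa=2(\delta_0+\delta_1)$. On the other hand $R$ is the divisor of the determinant of $dp\colon T_\Lambda\to\ker(p^*T_P\to\oo(x))$. Hence $R=K_\Lambda+(n+1)h-x$, which gives $K_\Lambda$.
\end{proof}

\begin{lem}\label{lem:ch}
On $\Lambda_k$ we have $K=3y-(k-1)h$ and $2\ch_2(T_{\Lambda_k})=(k-1)h^2-6hy-3y^2$.
\end{lem}
\begin{proof}
The contact distribution of $I$ has Chern character $(n+1)(e^h+e^y)-2-2e^x$. As $\Lambda$ is Legendrian, its restriction to $\Lambda$ is an extension of $\Omega_\Lambda(x)$ by $T_\Lambda$. In degree two this reads
\[
\tfrac{n+1}2(h^2+y^2)-x^2=2\ch_2(T_\Lambda)+K_\Lambda x+\tfrac{n-1}2x^2.
\]
Together with \eqref{eq:K} this proves the case $k=n-1$. The other cases follow by adjunction.
\end{proof}

\subsection{The second step of the Hodge filtration}
\begin{prop}\label{prop:G1}
The characteristic cycle of $\mathcal M$ is the sum of a multiple of the zero section and of the cone over $\Lambda$, taken with multiplicity one. There is an exact sequence
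\begin{equation}\label{eq:G1}
0\to\Omega_P\to G_1\to p_*\oo_\Lambda(2x)\to0.
\end{equation}
\end{prop}
\begin{proof}
Put $\mathcal S=\Sym T_P$. By \cite[Lemme 5.1.13]{Sai1} and the polarization, $G$ is a Cohen--Macaulay $\mathcal S$-module and
\begin{equation}\label{eq:dual}
\mathcal Ext^n_{\mathcal S}(G,\mathcal S)\otimes\omega_P^{-1}\simeq G(n+1).
\end{equation}
The shift can be checked on $P\setminus\Delta$, where $G=G_0\oplus G_1$ and $G_1=G_0^\vee$.

At a smooth point of $\Delta=\{t=0\}$, the canonical extension $\overline V$ has a basis $e_1,\dots,e_{2n}$ with $\nabla e_1=e_2\,dt/t$ and the other $e_i$ flat. Then $F_k\mathcal M=\overline V+\oo\, t^{-k}e_2$ for $k\geq1$. This gives the multiplicity along $\Lambda$.

No further component of the characteristic variety lies over the nodes of a plane section, because the product of the two logarithms of monodromy is zero there. None lies over the cusps either. Indeed, the Weierstrass family has smooth total space, and each of its fibres has at most one critical point, of corank one.

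So a further component would be the conormal space of a subvariety $W$ of codimension at least three; choose $W$ maximal. Since $p$ is finite, this component meets the zero section and the cone over $\Lambda$ in codimension at least two. This is impossible at a general point of $W$, as the support of a Cohen--Macaulay module is locally connected in codimension one.

The sheaf $\mathcal L$ defined by $G$ on $I=\operatorname{Proj}\mathcal S$ is thus a Cohen--Macaulay sheaf of rank one on $\Lambda$, hence a line bundle. The normal bundle of $\Lambda$ in $I$ has determinant $K_\Lambda+nx$. So \eqref{eq:dual} and \eqref{eq:K} give
\[
2\mathcal L=K_\Lambda+(n+1)h-x=2x.
\]
At a general point the natural map $p^*G_0\to\mathcal L$ takes the coefficient of $e_1$, so it is a non-zero multiple of $\alpha_a$. It therefore factors through the quotient $\oo(x)$ of $p^*T_P$. Then $\mathcal L-x$ is effective and torsion, and $\mathcal L=\oo(x)$.

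Finally, by \eqref{eq:dual} and graded local duality, the degree $k$ part of the local cohomology of $G$ along the zero section is $R\mathcal Hom(G_{1-k},\oo_P)$. We obtain exact triangles
\[
R\mathcal Hom(G_{1-k},\oo_P)\to G_k\to p_*\mathcal L(kx).
\]
For $k=1$ this is \eqref{eq:G1}.
\end{proof}

\section{The dual variety of the discriminant}\label{sec:dual}
From now on $n\geq4$. In this section we prove Theorem \ref{thm:main}. The invariants in cases (a) and (b) are collected in the following table, whose last column refers to the relevant proposition.
\begin{equation}\label{table}
\begin{array}{|c|c|c|c|}
\hline
\text{normalization of }Y&\deg Y&\deg\Delta&\text{Prop.}\\
\hline
\text{K3 surface}&2n-2&6(n+3)&\ref{prop:surface}\\
\text{Enriques surface}&2n&6(n+2)&\ref{prop:surface}\\
\text{abelian or bielliptic surface}&2n+2&6(n+1)&\ref{prop:surface}\\
\text{cubic fourfold }(n=5)&3&48&\ref{prop:cubic}\\
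\hline
\end{array}
\end{equation}

\subsection{Riemann--Roch formula on the conormal variety}
\begin{prop}\label{prop:RR}
We have
\begin{align}
24\,h^0(\Lambda_3,2y-2h)&=\delta_1-3\delta_2+2\delta_3=24\bigl(\chi(\Lambda_3,2y-2h)+n+1\bigr),\label{eq:A}\\
24\,h^0(\Lambda_3,2y-h)&=-\delta_1+3\delta_2+2\delta_3,\label{eq:B}\\
24\,\chi(\oo_{\Lambda_3})&=2\delta_0-9\delta_1+21\delta_2-18\delta_3.\label{eq:C}
\end{align}
Moreover $\delta_0$ and $\delta_1$ are divisible by $6$.
\end{prop}
\begin{proof}
For a divisor $M$ on $\Lambda_3$ put $m=M-\frac12(3y-2h)$. By Lemma \ref{lem:ch} the Riemann--Roch formula is
\[
24\,\chi(\Lambda_3,M)=4m^3-m(2h^2-6hy-3y^2).
\]
For $M=0$ and $M=2y-h$ we find the right-hand sides of \eqref{eq:C} and \eqref{eq:B}. For $M=2y-2h$ we find $-2\delta_0-\delta_1-3\delta_2+2\delta_3$. By \eqref{eq:K} this gives the second equality in \eqref{eq:A}.

The restriction of $\mathcal M$ to a general $\PP^k\subset P$ is non-characteristic. One of the graded pieces of its de Rham complex is
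\begin{equation}\label{eq:DR}
\mathcal C_k=\bigl[\,T_P\otimes\Omega^{k-1}_{\PP^k}\to G_1\otimes\Omega^k_{\PP^k}\,\bigr],
\end{equation}
placed in degrees $-1$ and $0$. Saito's vanishing theorem \cite[Proposition 2.33]{Sai2} states that $\mathbb H^i(\mathcal C_k(j))=0$ for $i>0$ and $j>0$.

Take $k=4$ and $j=1,2$. By the Euler sequences, the first term of $\mathcal C_4(j)$ has a resolution by sums of $\oo(j-5)$, $\oo(j-4)$ and $\oo(j-3)$, so it is acyclic. Hence $G_1(-4)$ and $G_1(-3)$ have no higher cohomology on $\PP^4$. On $\PP^4$ the bundle $\Omega_P(-3)$ is acyclic, and the only cohomology of $\Omega_P(-4)$ is $H^4$, of dimension $n+1$. Now \eqref{eq:G1} gives \eqref{eq:A} and \eqref{eq:B}.

Subtracting these two formulas shows that $3$ divides $\delta_1$. Also $3\delta_1=\deg K_{\Lambda_1}$ is even. The claim on $\delta_0$ follows from \eqref{eq:K}.
\end{proof}

\subsection{Surfaces and cubic fourfolds}
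To pass from $Y$ to the fibres of $f$ we use the Radon transform \cite{Br}. It induces a bijection between the non-constant simple perverse sheaves on $P$ and those on $P^\vee$. This bijection commutes with duality and preserves the projectivized characteristic cycle in $I$. By Lemma \ref{lem:T} and Proposition \ref{prop:G1}, $V_\C$ corresponds to a self-dual simple perverse sheaf $\mathcal G$ on $P^\vee$ with projectivized characteristic cycle $\Lambda$. One recovers $V_\C$ as the non-constant part of the cohomology of $\mathcal G$ on hyperplanes.

\begin{prop}\label{prop:surface}
If $Y$ is not a hypersurface, then case (a) of Theorem \ref{thm:main} holds.
\end{prop}
\begin{proof}
By biduality the general fibre of $\Lambda\to Y$ is a linear subspace $\PP^c\subset P$, with $c=n-1-\dim Y>0$. Restricting \eqref{eq:K} to it gives $c+1=n-2$. So $Y$ is a surface. Let $S$ be its normalization.

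The divisor $K_\Lambda+(\dim\Lambda-1)h=3y$ is the pull-back of an ample divisor on the normal surface $S$. In this situation a theorem of Sommese \cite[Theorem 3.3]{So} says that $S$ is smooth and that $(\Lambda,h)$ is the projective bundle of a vector bundle $\mathcal E$ on $S$. The bundle $\mathcal E$ has rank $n-2$, and $K_S+\det\mathcal E=3y$.

The kernel $\mathcal T$ of $H^0(P,\oo(1))\otimes\oo_S\to\mathcal E$ has rank three, and its general fibre is the affine tangent space of $Y$. So the differential of $S\to P^\vee$ is a map $T_S\to\mathcal T(y)/\oo_S$. Its determinant is a non-zero section of $K_S+3y-\det\mathcal E=2K_S$. On the other hand $\delta_3=0$, $\delta_2=y^2$ and $\delta_1=y\cdot\det\mathcal E$, so \eqref{eq:A} gives
\[
0\leq\delta_1-3\delta_2=-K_S\cdot y.
\]
Hence $2K_S=0$, the map $S\to P^\vee$ is an immersion, and $\delta_1=3y^2$.

By \eqref{eq:A} and Serre duality, $\chi(\Lambda_3,y)=n+1$. The Koszul complex of $\Lambda_3\subset\Lambda$ shows that $\chi(\Lambda_3,y)=\chi(S,y)$, so
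\[
h^0(S,y)=\tfrac12y^2+\chi(\oo_S)=n+1.
\]
The surface $Y$ lies in no hyperplane, because $p$ is finite. Thus $P=|y|$, and we obtain the first three rows of \eqref{table}.

The sheaf $\mathcal G$ is a local system on the simply connected space $P^\vee\setminus Y$. Being simple and non-constant, it is supported on $Y$. In view of its characteristic cycle, it is the direct image of a rank one local system $w$ on $S$, and $w^2=1$ by self-duality. So $V=H^1(C,\Q_w)/H^1(S,\Q_w)$ for smooth $C\in|y|$. The Hodge structures agree because $V_\C$ is simple. If $N$ is the line bundle defined by $w$, then
\[
n=h^1(C,N)-h^1(S,N)=h^2(S,N-y)-h^2(S,N)=n+1-h^2(S,N).
\]
Therefore $N=K_S$.
\end{proof}

\begin{prop}\label{prop:cubic}
If $Y$ is a hypersurface, then case (b) or case (c) of Theorem \ref{thm:main} holds.
\end{prop}
\begin{proof}
The determinant of $dp^\vee\colon T_\Lambda\to\ker(p^{\vee*}T_{P^\vee}\to\oo(x))$ defines an effective divisor
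\[
R^\vee=K_\Lambda+(n+1)y-x=(n+3)y-(n-1)h.
\]
In particular
\begin{equation}\label{eq:ram}
(n+3)\delta_2\geq(n-1)\delta_1.
\end{equation}
So $3\delta_2>\delta_1$, and by \eqref{eq:B} there is an effective divisor $D\in|2y-h|$ on $\Lambda_3$, possibly zero. This gives $2\delta_2-\delta_1=D\cdot h\cdot y\geq0$. By \eqref{eq:A},
\[
0\leq\delta_1(\delta_1-3\delta_2+2\delta_3)\leq\delta_1^2-3\delta_1\delta_2+2\delta_2^2=(\delta_2-\delta_1)(2\delta_2-\delta_1).
\]
Hence either $\delta_2\geq\delta_1$, or $\delta_1=2\delta_2=4\delta_3$.

Suppose first that $\delta_2\geq\delta_1$. Then $\delta_0\leq\delta_1^2/\delta_2\leq\delta_1$, and \eqref{eq:K} gives the inequalities in (c). Assume that $Y$ is normal, of degree $e$. On a general curve section of $Y$ we have $R^\vee=0$ and $h=(e-1)y$. So $(n-1)(e-1)=n+3$, which forces $n=5$ and $e=3$. The Gauss map is then given by quadrics, and $\delta_2\leq12$. This contradicts $\delta_2\geq6(n+1)$, so we are in case (c).

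Suppose now that $\delta_1=2\delta_2=4\delta_3$. By \eqref{eq:ram} we have $n\leq5$. As $D\cdot y^2=0$ and $y$ is nef and big on $\Lambda_3$, the system $|D|$ has no moving part. Then \eqref{eq:B} gives
\[
(\delta_0,\delta_1,\delta_2,\delta_3)=(12(n-1),24,12,6).
\]

Let $n=4$, so that $\Lambda=\Lambda_3$. The preimage $\Sigma\subset\Lambda$ of a general hyperplane of $P^\vee$ is a smooth connected surface. It is disjoint from $D$, because $D\cdot h\cdot y=0$. So $K_\Sigma=2D|_\Sigma=0$, and Lemma \ref{lem:ch} gives $c_2(\Sigma)=4\delta_3=24$. Thus $\Sigma$ is a K3 surface, and $H^1(\oo_\Lambda)=0$ by Kawamata--Viehweg vanishing. Also $H^3(\oo_\Lambda)=0$, since $K_\Lambda\cdot y^2=-6$. Hence $\chi(\oo_\Lambda)\geq1$, whereas \eqref{eq:C} gives $\chi(\oo_\Lambda)=0$.

Therefore $n=5$. Now $R^\vee\cdot h^3=8\delta_1-4\delta_0=0$, so $R^\vee=0$ and $h\equiv2y$. The map $p^\vee\colon\Lambda\to\PP^5$ is unramified, hence an embedding by the theorem of Fulton and Hansen \cite{FH}. Its image has degree $\delta_0/16=3$.

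Since $\pi_1(\PP^5\setminus Y)=\Z/3$, there is no non-trivial self-dual simple local system on the complement of $Y$. So $\mathcal G$ is supported on $Y$. It is a local system there, hence constant. This is case (b).
\end{proof}

\section{Hyper-K\"ahler manifolds with a generic fibration}\label{sec:smooth}
In this section $X$ is a hyper-K\"ahler manifold with Beauville--Bogomolov--Fujiki form $q$, and $L$ is a line bundle as in Theorem \ref{thm:smooth}. We put $\ell=f^*\oo(1)$. Let $\Gamma$ be the first integral homology of a smooth fibre, $\theta$ the primitive alternating form defined by $L$ on $\Gamma$, and $d$ its Pfaffian. From now on $a\in\Gamma$ denotes a primitive vanishing cycle. These cycles are all conjugate up to sign.

\subsection{The Riemann--Roch polynomial}
\begin{lem}\label{lem:lattice}
The vanishing cycles generate $\Gamma$, the monodromy around $\Delta$ is $\gamma\mapsto\gamma\pm\theta(\gamma,a)a$, and $\theta(\Gamma,a)=\Z$. In particular the monodromy acts trivially on $\Xi=\Gamma^\vee/\Gamma$.
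\end{lem}
\begin{proof}
Let $r$ be a prime and $X^\circ=f^{-1}(P^\circ)$. Passing to $P^\circ$ and $X^\circ$ does not change the cohomology in degrees at most two. The Leray spectral sequence thus gives an exact sequence
\[
0=H^1(X,\Z/r)\to H^0(P^\circ,R^1f_*\Z/r)\to H^2(P,\Z/r)\to H^2(X,\Z/r).
\]
The last map is injective, because $\ell$ is primitive \cite{KV}. So no non-zero homomorphism $\Gamma\to\Z/r$ kills all vanishing cycles, and they generate $\Gamma$.

Write the monodromy as $\gamma\mapsto\gamma+c\,\theta(\gamma,a)a$ with $c\in\Q$. The form $c\,\theta$ is integral against every $a$, so $c\in\Z$. At a cusp $c\,\theta(a_1,a_2)=\pm1$, so both factors are $\pm1$.
\end{proof}

\begin{lem}\label{lem:RR}
Either $\delta_0=6(n+3)$ and $d=1$, or $\delta_0=6(n+1)$ and $d=n+1$. In the second case $b_2(X)\leq n+5$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:lattice} the kernel $\Xi$ of the polarization acts birationally on $X$ by translations, and these are isomorphisms in codimension one. By (G1) every vertical divisor is a pull-back from $P$. So for $g\in\Xi$ the class $g^*L-L$ is a multiple of $\ell$, and it is zero because $g$ has finite order. The theta group therefore acts on the reflexive sheaf $f_*L$, irreducibly on its general fibre. It follows that $f_*L\simeq\oo(k_0)^{\oplus d}$ for some $k_0$.

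Run the $L$-minimal model program over $P$ \cite{BCHM}. It consists of flops, again because vertical divisors are pull-backs. Its output is a hyper-K\"ahler manifold \cite{Na} on which $L$ has the same direct image, and no higher direct images. Euler characteristics of line bundles are birational invariants of hyper-K\"ahler manifolds \cite{Hu}. So $\chi(X,L+k\ell)=d\binom{k+k_0+n}{n}$ for all $k$. In the variable $z=q/2q(L,\ell)$, the Riemann--Roch polynomial of $X$ is thus
\[
d\binom{z+\varepsilon+n}{n}\qquad\text{for some }\varepsilon\in\Q.
\]

Over a general line of $P$, the class $c_2(X)$ is represented by the $\delta_0$ varieties $Z_b$ \cite[Section 4]{Sa1}. The lattice of $Z_b$ is $a^\perp/\Z a$, on which $\theta$ has Pfaffian $d$ because $\theta(\Gamma,a)=\Z$. The coefficient of $z^{n-1}$ is therefore
\[
\frac{d}{(n-1)!}\Bigl(\varepsilon+\frac{n+1}2\Bigr)=\frac{c_2(X)\,L^{n-1}\ell^{n-1}}{12\,((n-1)!)^2}=\frac{\delta_0\,d}{12\,(n-1)!}.
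\]
So $12\varepsilon=\delta_0-6(n+1)$. By Proposition \ref{prop:RR}, Theorem \ref{thm:main} and \eqref{table}, we have $\varepsilon\in\frac12\Z$ and $\varepsilon\leq1$. The Riemann--Roch polynomial has positive coefficients \cite{Ji}, so $\varepsilon>-1$. Its constant term is
\[
d\binom{\varepsilon+n}n=n+1.
\]
For $\varepsilon=\pm\frac12$ this would make $\binom{2n}n$ a divisor of $4^n(n+1)$. That is impossible, as there is a prime strictly between $n+1$ and $2n$. So $\varepsilon=1$ or $\varepsilon=0$.

If $\varepsilon=0$, the polynomial is that of $\Kum_n$ up to rescaling the variable. For such a polynomial the bound of Beckmann and Song \cite[Theorem 1.1]{BS}, found also by Sawon, is $b_2\leq n+5$.
\end{proof}

\subsection{The deformation type}
Lemma \ref{lem:RR} excludes Enriques surfaces. Two more cases have to be removed.

\begin{prop}\label{prop:noc}
Case (c) of Theorem \ref{thm:main} does not occur.
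\end{prop}
\begin{proof}
In case (c), Lemma \ref{lem:RR} gives $\delta_0=\delta_1=6(n+1)$. Then $\delta_1\leq\delta_2\leq\delta_1^2/\delta_0$ gives $\delta_2=\delta_1$, and $y\equiv h$ by the Hodge index theorem. By \eqref{eq:A} the numerically trivial bundle $2y-2h$ is non-trivial on $\Lambda_3$. By the Lefschetz theorem it is non-trivial on $\Lambda_2$ as well. Using Lemma \ref{lem:ch} we get
\[
h^0(\Lambda_2,2y-2h)=0,\qquad\chi(\Lambda_2,2y-2h)=\tfrac18K^2-\tfrac1{12}\ch_2=\tfrac56\delta_0=5(n+1).
\]

Consider the complex $\mathcal C_3$ of \eqref{eq:DR}. By the Euler sequences, the only cohomology of its first term is a one-dimensional $H^1$. On $\PP^3$ the bundle $\Omega_P(-4)$ has no sections and has Euler characteristic $-4n-3$. So \eqref{eq:G1} gives
\[
\dim\mathbb H^0(\mathcal C_3)\leq1,\qquad\chi(\mathcal C_3)=5(n+1)-(4n+3)+1=n+3.
\]
Hence $\dim\mathbb H^2(\mathcal C_3)\geq n+2$.

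This space is the $(3,3)$-part of $IH^5(\PP^3,V)$. It is dual to the $(1,1)$-part of $IH^1(\PP^3,V)=IH^1(P,V)$. By the decomposition theorem, $H^2(X)$ contains the direct sum of $IH^1(P,V)$, $H^2(P)$ and $IH^0(P,\bigwedge^2V)$. So $h^{1,1}(X)\geq n+4$ and $b_2(X)\geq n+6$. This contradicts Lemma \ref{lem:RR}.
\end{proof}

In cases (a) and (b), let $\Gamma_0$ be the lattice spanned by the vanishing cycles of the hyperplane sections, with coefficients in $\Z_w$ in case (a). An isomorphism of local systems $\Gamma_\Q\simeq\Gamma_{0,\Q}$ can be rescaled so that it matches the vanishing cycles. By Lemma \ref{lem:lattice} and the Picard--Lefschetz formula, it then identifies $(\Gamma,\theta)$ with $\Gamma_0$ and its intersection form.

\begin{lem}\label{lem:biell}
In case (a), the surface $S$ is not bielliptic.
\end{lem}
\begin{proof}
Suppose that it is, so that $d=n+1$. The intersection form on $H_1(C,\Z_w)$ is unimodular modulo torsion, and the quotient by the vanishing cycles is $H_1(S,\Z_w)$. So $d\leq t\,|\alpha\cdot\beta\cdot y|$, where $t$ is the order of the torsion of $H_1(S,\Z_w)$ and $\alpha,\beta$ is a basis of $H^1(S,\Z_w)$ modulo torsion.

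As $2K_S=0$, the surface $S$ is the quotient of a product of elliptic curves by $\Z/2$ or by $(\Z/2)^2$. Let $B$ be a general fibre of the Albanese map, and $A$ the support of a double fibre of the other elliptic fibration. The group $\pi_1(S)$ is generated by $H_1(B)$ and two elements, which act on it by $-1$ and $+1$. Their commutator is trivial in the first case, and a primitive element of $H_1(B)$ in the second.

This presentation gives $H_1(S,\Z_w)=\Z^2\oplus\Z/2$ in the first case and $H_1(S,\Z_w)=\Z^2$ in the second. In both cases $\alpha,\beta$ pull back to a basis of the anti-invariant part of $H^1$ of the canonical double cover, so $\alpha\cdot\beta\equiv\pm A$. Also $A\cdot B=2/t$. The elliptic curve $B$ maps birationally to $P^\vee$, so $y\cdot B\geq3$. Then
\[
n+1=\frac{y^2}2=\frac{(y\cdot A)(y\cdot B)}{A\cdot B}\geq\frac32\,t\,(y\cdot A)>d,
\]
a contradiction.
\end{proof}

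\begin{proof}[Proof of Theorem \ref{thm:smooth}]
We know that $S$ is a K3 or abelian surface, or that $Y$ is a smooth cubic fourfold. In each case we choose a known fibration $X_0\to P$ with the same polarized integral variation as $f$, together with a line bundle $L_0$ inducing $\theta$.

In the surface cases $y$ is primitive. Otherwise $|y|$ would contain a non-reduced curve, and $p$ would not be finite. Take the moduli space of stable sheaves with Mukai vector $v=(0,y,y^2)$ for a $v$-generic polarization. Let $X_0$ be this space if $S$ is a K3 surface, and its Albanese fibre over $|y|$ if $S$ is abelian. It is of $K3^{[n]}$-type, respectively of $\Kum_n$-type \cite{Yo}. Up to sign, the vector $(1,y,0)\in v^\perp$ gives a line bundle $L_0$ with $q(L_0,\ell)=1$. By the Fujiki relation its degree on the fibres is $1$, respectively $n+1$, so it induces $\theta$.

For a cubic fourfold let $X_0$ be the compactified intermediate Jacobian fibration, which is of OG10-type \cite{LSV,Sac}. Let $L_0$ be the closure of the relative theta divisor.

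The generic fibres of $X$ and $X_0$ are torsors under the same abelian variety $J$ over $k=\C(P)$. The bundles $L$ and $L_0$ map both of them to the $J^\vee$-torsor $\Pic^\theta(J)$, equivariantly for the isogeny $J\to J^\vee$. So their difference in $H^1(k,J)$ comes from a class $\xi\in H^1(k,\Xi)$, where $\Xi$ is constant.

Let $k'$ be the fraction field of the strict henselization of $P$ at a point of codimension one. Both torsors are trivial over $k'$, since the fibres in codimension one are reduced. So $\xi|_{k'}$ lies in the cokernel of $J(k')\to J^\vee(k')$. The cycle $a$ is primitive in both $\Gamma$ and $\Gamma^\vee$, so the N\'eron models of $J$ and $J^\vee$ have connected fibres. The isogeny between them is then \'etale and surjective, and this cokernel is zero.

Thus $\xi$ is unramified on $\PP^n$, and so $\xi=0$. It follows that $X$ is birational to $X_0$, hence deformation equivalent to it \cite{Hu}.
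\end{proof}

The threefold $\Lambda_3$ is not available in dimensions four and six, which contain the orbifolds of Nikulin type and O'Grady's sixfolds.

\begin{prob}
Does case (c) occur for a singular $X$? Do manifolds of OG6-type admit generic Lagrangian fibrations, and if so, what is the dual surface of the discriminant? What replaces \eqref{eq:A} when the conormal variety is singular or reducible?
\end{prob}

\end{document}
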